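\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bM}{\overline{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\av}{av}
\newcommand{\qed}{\hfill {\small Q.E.D.}\par\medskip}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\proofof}[1]{\noindent\textsc{Proof of {#1}.} }
\newcommand{\head}[1]{\bigskip\noindent\textsc{#1.}\ }

\begin{document}

\title{\textbf{Logarithmically superdiffusive random walks\\ in doubly
stochastic environments}}
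\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We study random walks on $\Z^d$ in doubly stochastic environments for
  which the $H_{-1}$ condition fails logarithmically. Assuming lattice
  symmetry, a tail bound and a weak form of mixing, we prove a quenched
  invariance principle with variance of order $t\sqrt{\log t}$. The
  normalization is explicit and depends only on the covariance of the
  drift. Neither ellipticity nor independence is required. For the
  randomly oriented Manhattan lattice in $\Z^3$ the mean square
  displacement is asymptotic to $\sqrt{2/\pi}\; t\sqrt{\log t}$. When
  only two of the three axes are oriented, we obtain an invariance
  principle and the asymptotics $(2/3\pi^2)^{1/3}\, t(\log t)^{2/3}$.
  This proves both three-dimensional predictions of Ledger, T\'oth and
  Valk\'o. The general theorem also covers the walk along the arrows of
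  the six-vertex model with weights $(1,1,2)$.

  \medskip\noindent
  MSC 2020: 60K37, 60F17 (35B27, 82B20).
\end{abstract}

\section{Introduction}
\label{sec-intro}

This paper is about nearest-neighbor random walks in random
environments on $\Z^d$, $d\ge2$. An environment is a stochastic matrix
$(p_{xy}(\omega))_{x,y\in\Z^d}$ with $p_{xy}=0$ for $|x-y|>1$. Here
$\omega$ is drawn from a probability space $(\Omega,\Pi)$, with
expectation $\E$ and shifts $(\tau_z)_{z\in\Z^d}$. The Markov chain
$(X_t)_{t\in\mathbb N}$ with this matrix, started at $x$, has law
$P^x_\omega$ and expectation $E^x_\omega$. We omit $x$ when $x=0$.

To the edge from $x$ to $x+e_i$ we attach a conductance and a flow,
\begin{equation}
  s_i(x):=\tfrac12\,(p_{x,x+e_i}+p_{x+e_i,x}),\qquad
  b_i(x):=p_{x,x+e_i}-p_{x+e_i,x}.
\end{equation}
The matrix is doubly stochastic exactly when $b$ is divergence-free. In
that case $\Pi$ is a steady state for the environment seen by the
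walker. Lenci \cite{le} showed that the ergodicity of such a state
requires transitivity but no ellipticity, and he deduced the quenched
invariance principle for doubly stochastic martingales. Of the three
obstacles to a limit theorem that he lists, this leaves one: the error
in the martingale approximation.

The size of that error is governed by a single function. Let $\Delta$
be the lattice Laplacian, and put
\begin{equation}
  \label{def-V}
  b^t:=e^{t\Delta}b,\qquad
  V(t):=\int_0^t \E\big[b_1(0)\,b^r_1(0)\big]\,dr
       =\int_0^t \E\big[b_1^{r/2}(0)^2\big]\,dr .
\end{equation}
Boundedness of $V$, and of its analogues for the other components, is
the \emph{$H_{-1}$ condition}. Under it Kozma and T\'oth \cite{kt}
proved the diffusive central limit theorem; see also \cite{t18,t26}.
For several natural models, however, $V$ diverges logarithmically. We
determine the scaling limit in this case.

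\begin{definition}
  \label{def-diff}
  Let $D(t)$ be a diagonal matrix with positive entries $D_i(t)$. The
  walk \emph{has diffusivity $D(t)$} if, as $t\to\infty$:
  \begin{itemize}
  \item[(a)] for $\Pi$-a.e.\ $\omega$, the process $\big((2tD(t))^{-1/2}
    X_{\lfloor rt\rfloor}\big)_{r\ge0}$ converges in law under
    $P_\omega$ to standard Brownian motion, in the locally uniform
    topology;
  \item[(b)] for each $i$, $E_\omega(X_t\cdot e_i)^2\sim2tD_i(t)$ for
    $\Pi$-a.e.\ $\omega$, and $\E E_\omega(X_t\cdot e_i)^2\sim2tD_i(t)$.
  \end{itemize}
\end{definition}

\head{Notational convention} We write $\nabla_if(x):=f(x+e_i)-f(x)$,
$\nabla^-_if(x):=f(x)-f(x-e_i)$, $\dv F:=\sum_i\nabla_i^-F_i$ and
$\Delta_D:=\dv D\nabla$. For a matrix field $k$, $(\dv
k)_i:=\sum_l\nabla^-_lk_{il}$. The norm of $L^q(\Pi)$ is
$\|\cdot\|_q$, and $\av$ is the average over a finite set. The positive
constants $c,C$ may change from line to line.

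\head{Assumptions} Our general theorem has four hypotheses.
\begin{itemize}
\item[(A1)] \emph{Double stochasticity}. Almost surely $\dv b=0$, and
  $s_i(x)\ge s_*$ for a constant $s_*>0$. (An edge may be passable in
  one direction only, so the walk need not be elliptic.)
\item[(A2)] \emph{Symmetry}. The law of the environment is invariant
  under all automorphisms of the graph $\Z^d$.
\item[(A3)] \emph{Critical flow}. The variables $Z_t:=\sqrt t\;b_1^t(0)$
  satisfy, for some $c>0$,
  \[
    \liminf_{t\to\infty}\E Z_t^2>0,\qquad
    \sup_{t>0}\E e^{c|Z_t|}<\infty .
  \]
\item[(A4)] \emph{Mixing}. There are $C,\gamma>0$ with the following
  property. If $R,K\ge1$ are integers and $F:\Omega\to[-1,1]$ depends
  only on the $p_{xy}$ with $x,y\in[-R,R]^d$, then
  \[
    \mathrm{Var}\Big(\av_{z\in\{1,\dots,K\}^d}F\circ\tau_{Rz}\Big)
    \le CK^{-\gamma}.
  \]
\end{itemize}
By (A3), $V'(t)\asymp1/t$ and $V(t)\asymp\log t$ for large $t$.

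\head{Results} The main result is the following.

\begin{theorem}
  \label{thm-main}
  Under \emph{(A1)--(A4)}, the walk has diffusivity
  $D(t)=\sqrt{2V(t)}\;\mathrm{Id}$.
\end{theorem}

Thus the conductances, and everything about the flow except its
covariance, disappear in the limit.

In the \emph{randomly oriented Manhattan lattice} \cite{re,ltv}, each
axis-parallel line of $\Z^d$ is given a direction by an independent
fair coin. The walker picks one of the $d$ lines through its position
uniformly, and takes one step in the direction of that line.

\begin{corollary}
  \label{cor-man}
  On the randomly oriented Manhattan lattice in $\Z^3$, the walk has
  diffusivity $(\log t/18\pi)^{1/2}\,\mathrm{Id}$. In particular, both
  almost surely and after averaging over $\omega$,
  \[
    E_\omega|X_t|^2\sim\sqrt{2/\pi}\;\,t\sqrt{\log t}.
  \]
\end{corollary}

The second example is a critical planar model with long-range
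dependence. Its construction is recalled in Section \ref{sec-ex}.

\begin{corollary}
  \label{cor-6v}
  Orient the edges of $\Z^2$ according to the six-vertex model with
  weights $(1,1,2)$ and zero slope. Let the walker follow one of the two
  outgoing arrows, chosen uniformly. Then the walk has diffusivity
  $\sqrt{2V(t)}\;\mathrm{Id}$, which is of order $\sqrt{\log t}$.
\end{corollary}

The method also reaches a different logarithmic exponent. In the
\emph{two-axis model} on $\Z^3$, only the lines parallel to $e_1$ and
$e_2$ are oriented. If the walker picks the line parallel to $e_3$, it
steps to either neighbor on that line with probability $1/2$.

\begin{theorem}
  \label{thm-two}
  The two-axis model has diffusivity
  \[
    D_1(t)=D_2(t)=(96\pi^2)^{-1/3}(\log t)^{2/3},\qquad D_3(t)=\tfrac16 .
  \]
  In particular, $E_\omega|X_t|^2\sim\big(\frac{2}{3\pi^2}\big)^{1/3}
  t(\log t)^{2/3}$, both almost surely and after averaging over $\omega$.
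\end{theorem}

\head{Discussion} Ledger, T\'oth and Valk\'o \cite{ltv} predicted the
orders $t\sqrt{\log t}$ and $t(\log t)^{2/3}$ for the two
three-dimensional models, which they consider in continuous time. In the
sense of Laplace transforms, they proved the annealed lower bounds
$t\log\log t$ and $t\sqrt{\log t}$, respectively, and the upper bound
$t\log t$. The superdiffusivity of the first model is also studied in
the recent preprint \cite{ng}. We are not aware of an earlier invariance
principle for any of our three examples. The exponent $2/3$ is known
from two-dimensional driven systems \cite{ya,cmt}.

The closest earlier results concern Brownian motion in the curl of the
planar Gaussian free field. T\'oth and Valk\'o \cite{tv} conjectured the
order $t\sqrt{\log t}$. It was proved up to $\log\log t$ corrections in
\cite{cht}, and up to constants by Chatzigeorgiou, Morfe, Otto and Wang
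\cite{cmow}. Armstrong, Bou-Rabee and Kuusi \cite{abk} then proved a
quenched invariance principle, with the sharp constant and with error
estimates. Their stream matrix need not be Gaussian, but it must be a sum
of independent fields, one for each scale and each of finite range. Our
examples do not come with such a decomposition. The Manhattan flow is
constant along infinite lines, and the six-vertex arrows form a critical
Gibbs measure. Theorem \ref{thm-main} shows that no decomposition is
needed. Unlike \cite{abk}, it gives no rate of convergence.

The proof tracks one number, which measures how far harmonic functions
are from obeying the law ``flux $=D\,\times$ gradient'' at a given
scale. The main estimate (Proposition \ref{prop-step}) says that this
number is almost nonincreasing in the scale, provided $D$ is updated by
second-order perturbation theory. The estimate holds \emph{whether or
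not the number is small}. It therefore gives bounds of the right order
before anything has been homogenized. It then suffices to find one scale
at which the number is small, and to apply the same estimate from there.

Two ideas are borrowed. Adding the scales of the flow successively, by a
two-scale expansion, comes from \cite{cmow,abk}. The subadditive
matrices of Section \ref{sec-ren}, and the pigeonhole and div-curl
argument for Lemma \ref{lem-scale}, are adapted from \cite{akm,ak}.

We have not verified (A3) and (A4) for the six-vertex model with other
weights. The planar Manhattan lattice, whose transience is proved in
\cite{bp}, is outside our scope, since there $V$ grows like a power.

\medskip

Section \ref{sec-str} writes the generator in divergence form and
collects rough estimates. Section \ref{sec-ren} contains the
renormalization. In Section \ref{sec-ip} we prove Theorems
\ref{thm-main} and \ref{thm-two}, and in Section \ref{sec-ex} we check
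the assumptions for the examples.

\section{The stream tensor}
\label{sec-str}

The two theorems are proved together. We call their settings the
\emph{isotropic case} and the \emph{two-axis case}. In both, the law of
the environment is invariant under translations and coordinate
reflections, (A1) and (A4) hold, and every component of $b$ satisfies
the exponential bound of (A3). For the two-axis model this is checked in
Section \ref{sec-ex}.

Scales are indexed by a large integer $n$, and we set
\[
  h=h_n:=\lceil(\log n)^2\rceil,\qquad \ell_n:=2^{n-h_n}.
\]
A random variable depending on $n$ is \emph{moderate} if each of its
$L^q$ norms, $q<\infty$, is at most polynomial in $n$. It is
\emph{negligible} if each of these norms decays faster than every power
of $n$. For instance, $2^{-ch}$ is negligible, and so is the product of
a negligible variable and a moderate one. The letter $\eps$ denotes
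negligible variables, which never depend on the functions $u,v$ in the
formula at hand. An event holds \emph{with overwhelming probability}
(w.o.p.)\ if the indicator of its complement is negligible.

Let $D$ be diagonal with $tD_i\ge1/2$ for all $i$. The kernel $\pi_t^D$
of $e^{t\Delta_D}$ obeys the standard bounds
\begin{equation}
  \label{heat}
  |(D^{1/2}\nabla)^r\pi_t^D(x)|\le Ct^{-r/2}(\det tD)^{-1/2}
  \exp\big(-|(tD)^{-1/2}x|\big),\qquad r=0,1,2.
\end{equation}
(The kernel is a product of one-dimensional kernels. For each factor,
shift the contour of the Fourier integral by $(tD_i)^{-1/2}$.) We write
$\pi_t$ when $D=\mathrm{Id}$.

Define the stationary fields
\[
  \Psi^n:=\int_0^{4^n}b^t\,dt,\qquad
  k^n_{il}:=\nabla_i\Psi^n_l-\nabla_l\Psi^n_i .
\]
Since $\dv\Psi^n=0$, we have $\dv k^n=-\Delta\Psi^n=b-b^{4^n}$. So $k^n$
is a stream tensor for the part of the flow that lives on scales below
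$2^n$.

\begin{lemma}
  \label{lem-psi}
  Let $B$ be a cube of side $2^j$, $j\ge1$, and let $r\le2$. The
  variables
  \[
    2^{(r-1)j}\max_B|\nabla^r(\Psi^j-\Psi^{j-1})|,\qquad
    2^j\max_B|b^{4^j}|
  \]
  have exponential tails, uniformly in $j$. Moreover
  $\|\nabla(\Psi^N-\Psi^n)(0)\|_4\le C\sqrt{N-n}$.
\end{lemma}

\proof Let $4^{j-1}\le t\le4^j$ and $x_0\in B$. By (\ref{heat}) and
$b^t=\pi_{t/2}*b^{t/2}$,
\[
  \max_B|\nabla^rb^t|\le Ct^{-(d+r)/2}\sum_x
  e^{-|x-x_0|/\sqrt t}\,|b^{t/2}(x)| .
\]
By (A3) and convexity, $t^{(1+r)/2}$ times the right side has a bounded
exponential moment. Integrating in $t$ gives the first assertion.

Put $f_j:=\nabla(\Psi^j-\Psi^{j-1})$, and let $A_i$ denote averaging
over the dyadic blocks of side $2^i$. For $i\le j$, the case $r=2$ gives
$\|f_j-A_if_j\|_4\le C2^{i-j}$. For $i\ge j$, the case $r=0$ and
telescoping give $\|A_if_j\|_4\le C2^{j-i}$. Hence
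$\|(A_{i-1}-A_i)f_j\|_4\le C2^{-|i-j|}$. Apply Burkholder's inequality
to the dyadic martingale of $\sum_{n<j\le N}f_j$ on a block whose side
tends to infinity. By stationarity,
\[
  \Big\|\sum_{n<j\le N}f_j(0)\Big\|_4^2\le
  C\sum_i\Big(\sum_{n<j\le N}2^{-|i-j|}\Big)^2\le C(N-n).
\]
\qed

Union bounds now give two facts that we use throughout.
\begin{itemize}
\item[(S1)] Let $n\le N\le2n$ and let $B$ have side at most $4^n$. Then
  $\max_B(|k^N|+2^N|b^{4^N}|)$ and $2^n\max_B|\nabla(k^N-k^n)|$ are
  moderate. They are at most $n^4$ outside an event of probability
  $Ce^{-n^2}$.
\item[(S2)] Let $n\le N\le n+10h$ and let $B$ have side at most
  $2^{n+10h}$. Then $\max_B|k^N-k^n|\le n^{1/12}$ w.o.p.
\end{itemize}

Let $Lu(x):=\sum_yp_{xy}(u(y)-u(x))$ and $\tilde
u_i(x):=\frac12(u(x)+u(x+e_i))$. Double stochasticity gives
$Lu=\sum_i\nabla_i^-(s_i\nabla_iu+b_i\tilde u_i)$. We regard
$k_{il}(x)$ as attached to the plaquette spanned at $x$ by $e_i$ and
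$e_l$. For a unit cube $\square$ of the lattice and a vector field $F$,
set
\[
  a^n_\square(u,F):=2^{1-d}\!\sum_{\text{edges of }\square}\!
  s_i\,\nabla_iu\,F_i\;+\;2^{2-d}\!\!\sum_{\text{plaquettes of }\square}\!\!
  k^n_{il}\,\big(\overline{\nabla_iu}\;\overline{F_l}
  -\overline{\nabla_lu}\;\overline{F_i}\big).
\]
A bar denotes the mean over the two parallel edges of the plaquette.
The circulation of the field $(\tilde u_i\nabla_iv)_i$ around a
plaquette equals $\overline{\nabla_iu}\;\overline{\nabla_lv}
-\overline{\nabla_lu}\;\overline{\nabla_iv}$. Summation by parts
therefore gives, for finitely supported $v$,
\begin{equation}
  \label{form}
  -\sum_xv\,Lu=\sum_\square a^n_\square(u,\nabla v)
  +\sum_{x,i}b_i^{4^n}\,\tilde u_i\,\nabla_iv .
\end{equation}

From now on a \emph{cube} is a set $Q=x+[0,\ell]^d$ with $x\in\Z^d$ and
$\ell$ a power of two. Evaluating a field at a cube means evaluating it
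at the corner $x$. We write $\|\cdot\|_Q$ for the root mean square over
the sites, or over the edges, of $Q$. Put $a^n_Q:=\av_{\square\subset
Q}a^n_\square$. The \emph{energy} and the \emph{mean flux} of $u$ are
defined by
\[
  \cE_Q(u):=a_Q^n(u,\nabla u),\qquad q^n_Q(u)\cdot e_i:=a^n_Q(u,e_i).
\]
The energy does not depend on $n$, and $\cE_Q(u)\asymp\|\nabla
u\|_Q^2$. The \emph{mean gradient} $g_Q(u)$ is obtained by averaging
$\nabla_iu$ over the edges of each $\square$ parallel to $e_i$, and then
over $\square\subset Q$. If $Q$ is tiled by equal cubes, each of the
three quantities is the average of its values on the tiles.

Suppose that $Q$ has side $\ell\le\ell_n$ and $v=0$ on $\partial Q$. The
last sum in (\ref{form}) does not change when a constant is added to
$u$. Hence, by Poincar\'e's inequality,
\begin{equation}
  \label{weak}
  \Big|a^n_Q(u,\nabla v)+\ell^{-d}\sum_{x\in Q}v\,Lu\Big|\le
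  CA\,2^{-h}\|\nabla u\|_Q\|\nabla v\|_Q,
\end{equation}
where $A:=1+\max_Q(|k^n|+2^n|b^{4^n}|)$ is moderate. This gives a
div-curl lemma.

\begin{lemma}
  \label{lem-dc}
  Let $Q$ and $A$ be as above, and tile $Q$ by cubes $y$ of side
  $\eta\ell$. Let $\varphi:Q\to[0,1]$ vanish on $\partial Q$, with
  $|\nabla\varphi|\le C/\ell$. For all functions $u,w$ and every vector
  field $G$ that is constant on each $y$,
  \begin{multline*}
    \Big|\av_y\varphi(y)\big(\cE_y(u)-G_y\cdot q^n_y(u)\big)\Big|
    \le C\|Lu\|_Q\|u-w\|_Q\\
    +CA\|\nabla u\|_Q\Big(\frac{\|u-w\|_Q}{\ell}+\|\nabla w-G\|_Q
    +(\eta+2^{-h})\|\nabla(u-w)\|_Q\Big).
  \end{multline*}
\end{lemma}

\proof Use (\ref{weak}) with $v=\varphi(u-w)$. On $y$, the field
$\nabla v$ differs from $\varphi(y)(\nabla u-G_y)$ by at most
$C(|u-w|/\ell+|\nabla w-G|+\eta|\nabla(u-w)|)$.
\qed

Finally we need two rough bounds on the continuous-time walk $Y$ with
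generator $L$. By (A1) and Nash's inequality (see \cite[Prop.~3]{kt}),
\begin{equation}
  \label{nash}
  P_\omega^x(Y_t=y)\le Ct^{-d/2}\qquad\text{for all }x,y\text{ and }t>0.
\end{equation}
The second bound follows by the method of Davies \cite{da}.

\begin{lemma}
  \label{lem-dav}
  Outside an event of probability $Ce^{-n^2}$, for all $|x|\le3^n$ and
  $1\le t\le8^n$,
  \[
    P^x_\omega\Big(\sup_{r\le t}|Y_r-x|\ge n^7\sqrt t\Big)\le Ce^{-n^2}.
  \]
\end{lemma}

\proof Work on the event of (S1), with $N=2n$ and $B$ the cube of side
$4^n$ centered at the origin. Put $\lambda:=n^{-4}t^{-1/2}$ and
$\zeta(y):=\lambda\min(|y-x|,n^7\sqrt t)$. Use (\ref{form}) at level $N$
with $u=e^\zeta f$ and $v=e^{-\zeta}f$, for finitely supported $f$.

Where $\zeta$ is constant, $a^N_\square(u,\nabla v)\ge0$. Every other
$\square$ lies in $B$. There, with $|f|$ and $|\nabla f|$ denoting
maxima over $\square$,
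\[
  a^N_\square(u,\nabla v)\ge c|\nabla f|^2-Cn^4\lambda|f|
  (|\nabla f|+\lambda|f|)\ge-C|f|^2/t .
\]
The last sum in (\ref{form}) equals $-\sum b_i^{4^N}(x)f(x)f(x+e_i)
\sinh\nabla_i\zeta(x)$. Its absolute value is at most
$C\lambda n^44^{-n}\sum f^2\le(C/t)\sum f^2$.

Consequently $e^{-\zeta}e^{rL}e^\zeta$ has norm at most $C$ on
$\ell^2(\Z^d)$ for $r\le2t$. Thus $P^x_\omega(Y_r=y)\le Ce^{-n^3}$
whenever $|y-x|\ge n^7\sqrt t$. On leaving the ball, the walk lands on
one of at most $C^n$ sites, and it stays there for a unit time with
probability at least $1/e$. Sum over these sites and integrate over
$r\le t+1$.
\qed

\section{Renormalization}
\label{sec-ren}

Call $u$ \emph{harmonic in $Q$} if $Lu=0$ at the interior sites of $Q$.
Write $\Gamma^n_Q(u):=(g_Q(u),q^n_Q(u))\in\R^{2d}$. For
$\xi=(\xi^g,\xi^q)\in\R^{2d}$, define
\begin{equation}
  \label{def-M}
  M^n_Q(\xi):=\max_u\big(2\,\xi\cdot\Gamma^n_Q(u)-\cE_Q(u)\big)
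  =\max_u\frac{(\xi\cdot\Gamma^n_Q(u))^2}{\cE_Q(u)} .
\end{equation}
The maxima are over functions harmonic in $Q$, nonconstant in the second
expression. This is a nonnegative quadratic form, which we identify with
its matrix. A maximizer $v$ of the first expression satisfies, for all
harmonic $u$,
\begin{equation}
  \label{maxim}
  \Gamma^n_Q(v)=M^n_Q\,\xi,\qquad
  2\,\xi\cdot\Gamma^n_Q(u)-\cE_Q(u)=M^n_Q(\xi)-\cE_Q(u-v).
\end{equation}
Also $M_Q^n(\xi)\le C(1+\max_Q|k^n|)^2|\xi|^2$, so all the matrices that
occur below are moderate.

Let $\bM_n:=\E M^n_Q$ for a cube $Q$ of side $\ell_n$. By reflection
symmetry,
\begin{equation}
  \label{diag}
  \bM_n(\xi)=\sum_i\big(\alpha_i(\xi^g_i)^2+2\mu_i\,\xi_i^g\xi_i^q
  +\beta_i(\xi^q_i)^2\big),
\end{equation}
with coefficients depending on $n$. They are the same for all $i$ in the
isotropic case, and for $i=1,2$ in the two-axis case. For a positive
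diagonal matrix $D$, put
\[
  J_n^\pm(D):=\max_i\ D_i^{-1}\,\bM_n(\mp D_ie_i,e_i).
\]
If $J_n^+(D)$ is small, then $q^n_Q\approx Dg_Q$ for all harmonic
functions. The goal of this section is the following.

\begin{proposition}
  \label{prop-hom}
  There are diagonal matrices $D^n$ such that, for large $n$,
  \[
    J_n^+(D^n)\le Cn^{-1/160},\qquad J^-_n(D^n)\le C,
  \]
  and $D^n_i\sim D_i(4^n)$ for every $i$. Here $D(t)$ is the matrix of
  Theorem \ref{thm-main} or of Theorem \ref{thm-two}.
\end{proposition}

The expected order of $D^n$ is
\[
  \nu=\nu(n):=n^{1/2}\,\mathrm{Id}\quad\text{(isotropic)},\qquad
  \nu:=\mathrm{diag}(n^{2/3},n^{2/3},1)\quad\text{(two-axis)}.
\]
In both cases $\nu_i\nu_l\ge n^{2/3}$ for $i\ne l$. So, for an
antisymmetric matrix $\kappa$,
\begin{equation}
  \label{gap}
  |\kappa|\le Cn^{1/12}\quad\Longrightarrow\quad
  |\nu^{-1/2}\kappa\,\nu^{-1/2}|\le Cn^{-1/4}.
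\end{equation}
Set $|\xi|_\nu^2:=\xi^g\cdot\nu^{-1}\xi^g+\xi^q\cdot\nu\,\xi^q$ and
$\Theta_n:=1+\max_{|\xi|_\nu=1}\bM_n(\xi)$.

We call a diagonal matrix $D$ \emph{admissible at level $n$} if
$\nu/C_0\le D\le C_0\nu$, and if $D$ is scalar in the isotropic case and
has $D_1=D_2$ in the two-axis case. Constants, and the meaning of
``$n$ large'', may depend on $C_0$. For admissible $D$, (\ref{diag})
gives $\Theta_n\asymp1+J_n^+(D)+J_n^-(D)$.

The mixing assumption is used only in the next lemma.

\begin{lemma}
  \label{lem-av}
  Let $y$ be a cube of side $2^{n+h}$, tiled by cubes $z$ of side
  $\ell_n$. Then $\av_zM_z^n-\bM_n$ is negligible. For $u$ harmonic in
  $y$, $\xi\in\R^{2d}$ and $n\le N\le n+10h$,
  \begin{align}
    |\xi\cdot\Gamma^n_y(u)|&\le\big(\bM_n(\xi)^{1/2}+\eps|\xi|\big)\,
    \cE_y(u)^{1/2},\label{av1}\\
    \av_z|\nu^{1/2}g_z(u)|&\le\big(C\Theta_n^{1/2}+\eps\big)\,
    \cE_y(u)^{1/2},\label{av2}\\
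    |\nu^{-1/2}(q^N_y(u)-q^n_y(u))|&\le\big(Cn^{-1/4}\Theta_n^{1/2}
    +\eps\big)\,\cE_y(u)^{1/2}.\label{av3}
  \end{align}
\end{lemma}

\proof Let $R:=2^{n+\lceil h/2\rceil}$. The field $k^n$ is a
convolution of $b$. Restricting its kernel to $|x|\le R/4$ changes $k^n$
by at most $C4^n\exp(-c2^{h/2})$, by (\ref{heat}). It therefore changes
$M_z^n$ by a negligible amount. By (S1), so does truncating the entries
of the resulting matrix at $\pm n^9$. After these two changes, the
average over the tiles of a cube of side $R$ depends only on the
environment in the concentric cube of side $2R$. Now (A4), with
$K=2^{\lfloor h/2\rfloor}$, proves the first assertion.

By (\ref{def-M}), $|\xi\cdot\Gamma_z^n(u)|\le
M_z^n(\xi)^{1/2}\cE_z(u)^{1/2}$. Averaging over $z$ and using the
Cauchy--Schwarz inequality gives (\ref{av1}) and (\ref{av2}).

By (S1), the oscillation of $k^N-k^n$ on $z$ is negligible. So, for
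constant vectors $P$,
\begin{equation}
  \label{freeze}
  P\cdot q^N_z(u)=P\cdot q_z^n(u)+g_z(u)\cdot(k^N-k^n)(z)P
  +O\big(\eps|P|\,\|\nabla u\|_z\big).
\end{equation}
Now (\ref{av3}) follows from (S2), (\ref{gap}) and (\ref{av2}).
\qed

Here is the main estimate.

\begin{proposition}
  \label{prop-step}
  Let $n$ be large and $D$ admissible at level $n$. Let $N=n+m$, with
  $n^{7/8}\le m\le3n^{7/8}$. There is a diagonal matrix $W\ge0$ such
  that
  \begin{equation}
    \label{step}
    J_N^\pm(D+W)\le J_n^\pm(D)+Cn^{-3/16}\,\Theta_n .
  \end{equation}
  In the isotropic case $W$ is scalar, and $W_1\sim(V(4^N)-V(4^n))/D_1$.
  In the two-axis case,
  \[
    W_1=W_2\sim\frac{m\log2}{18\pi\sqrt{D_1D_3}},\qquad W_3=0 .
  \]
  These asymptotics, as $n\to\infty$, are uniform in $m$ and $D$.
\end{proposition}

\proof \emph{Step 1: the test fields.} We set aside $2h$ scales at each
end of the block. Put $t_1:=4^{n+2h}$, $t_2:=4^{N-2h}$ and
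\[
  \Psi:=\Psi^{N-2h}-\Psi^{n+2h},\qquad \kappa:=k^{N-2h}-k^{n+2h},\qquad
  \kappa':=k^N-k^n-\kappa .
\]
Define $\Phi:=\Delta_D^{-1}\Delta\Psi$ by the spectral calculus of the
shifts. The multiplier is bounded by $C$. Thus $\Phi$ is stationary and
divergence-free, and $-\Delta_D\Phi=b^{t_1}-b^{t_2}=\dv\kappa$. Set
\[
  W_j:=\E|D^{1/2}\nabla\Phi_j(0)|^2,\qquad
  \hat\kappa_{il}:=D_i\nabla_i\Phi_l-D_l\nabla_l\Phi_i .
\]
Then $\hat\kappa$ is antisymmetric and $\dv\hat\kappa=\dv\kappa$.

Fix a direction $j$. The field $F:=\kappa e_j-D\nabla\Phi_j$ is
divergence-free. We claim that $F=\dv\sigma$ for a stationary
antisymmetric $\sigma$, that
\begin{equation}
  \label{sizes}
  2^{2h-N}(|\Phi|+|\sigma|),\quad|\nabla\Phi|,\quad
  2^{n+2h}|\nabla^2\Phi|\quad\text{are moderate at each site,}
\end{equation}
and that, for every $l$,
\begin{equation}
  \label{L4}
  \|D^{1/2}\nabla\Phi_l(0)\|_4^2\le CD_l\,m/n .
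\end{equation}
Lemma \ref{lem-psi} gives the bounds (\ref{sizes}) with $\Psi$ in place
of $\Phi$ and $\sigma$.

In the isotropic case $\Phi=\Psi/D_1$ and $F=-\nabla_j\Psi$. We may take
\[
  \sigma_{il}(x):=\delta_{ij}\Psi_l(x+e_j)-\delta_{lj}\Psi_i(x+e_j),
\]
and both claims follow from Lemma \ref{lem-psi}. The spectral theorem
and $V'(t)\le C/t$ give
\[
  D_1W_1=2V(t_1+t_2)-V(2t_1)-V(2t_2)=V(4^N)-V(4^n)+O(h).
\]
The main term is of order $m$, so $W$ has the stated asymptotics.

In the two-axis case take $\sigma_{il}:=(-\Delta)^{-1}(\nabla_iF_l
-\nabla_lF_i)$. This is obtained from $\Psi$ by a multiplier bounded by
$Cn$, so the bounds (\ref{sizes}) hold in $L^2$. All the fields are
linear combinations of independent signs. By Khintchine's inequality
their $L^q$ norms are comparable to their $L^2$ norms. Further, $b_3=0$,
and $3b_1$ is a field of independent signs indexed by $(x_2,x_3)$. With
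$\lambda_i:=2-2\cos\theta_i$,
\[
  W_1=\frac19\int_{[-\pi,\pi]^2}\frac{\big(e^{-t_1(\lambda_2+\lambda_3)}
  -e^{-t_2(\lambda_2+\lambda_3)}\big)^2}{D_2\lambda_2+D_3\lambda_3}\,
  \frac{d\theta_2\,d\theta_3}{4\pi^2}
  \sim\frac1{36\pi^2}\cdot\frac{2\pi}{\sqrt{D_2D_3}}\cdot m\log2 .
\]
Indeed, only $|\theta|\le2^{-n/2}$ contributes, and there
$\lambda_i\sim\theta_i^2$. The last two factors are the angular and the
radial integral. In particular $W_l\le CD_l\,m/n$, which gives
(\ref{L4}).

\medskip\noindent
\emph{Step 2: the mean flux at level $N$.} Fix a sign, and put
\[
  \psi:=\mp\Phi_j,\qquad P:=e_j+\nabla\psi,\qquad
  \rho:=\hat\kappa\nabla\psi\mp W_je_j .
\]
Let $Q$ have side $\ell_N\ge2^{N-h-1}$. Tile it by cubes $y$ of side
$2^{n+h}$, and tile these by cubes $z$ of side $\ell_n$. Choose a cutoff
$\chi:Q\to[0,1]$ that vanishes within distance $2$ of $\partial Q$,
equals $1$ outside a boundary layer of relative volume $C2^{-h/2}$, and
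has $|\nabla\chi|\le C2^{h/2}/\ell_N$. By (\ref{sizes}),
\begin{equation}
  \label{cutoff}
  \|\nabla(\chi\psi)-\nabla\psi\|_Q+\|\dv(\chi\sigma)-F\|_Q\le\eps .
\end{equation}

Let $u$ be harmonic in $Q$, and write $\approx$ for equality up to
$\eps\|\nabla u\|_Q$. By (\ref{weak}),
\[
  e_j\cdot q_Q^N(u)\approx a^N_Q(u,e_j)+a^N_Q(u,\nabla(\chi\psi)).
\]
Decompose $k^N=k^n+\kappa'+\kappa$. In the last term we may replace
$\kappa$ by $\hat\kappa$: by the summation by parts that gave
(\ref{form}), only the divergence of the tensor matters there. Next,
remove $\chi$ by (\ref{cutoff}).

The fields $P$, $\kappa$, $\hat\kappa$ vary on the scale $2^{n+2h}$. By
(\ref{sizes}) and Lemma \ref{lem-psi}, we may freeze them on each $y$.
As in (\ref{freeze}), we may freeze $\kappa'$ on each $z$. Omitting the
argument $u$, we get
\[
  e_j\cdot q_Q^N\approx\av_y\Big(P(y)\cdot q^n_y+g_y\cdot(\kappa e_j
  +\hat\kappa\nabla\psi)(y)+\av_{z\subset y}g_z\cdot\kappa'(z)P(y)\Big).
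\]
The field $\dv(\chi\sigma)$ is divergence-free and supported inside $Q$,
so it is orthogonal to $\nabla u$. By (\ref{cutoff}), $\av_yg_y\cdot
F(y)\approx0$. Hence $\kappa e_j$ may be replaced by
$D\nabla\Phi_j=\mp D\nabla\psi$. We arrive at
\begin{equation}
  \label{expand}
  e_j\cdot\big(q^N_Q\mp(D+W)g_Q\big)\approx
  \av_y\Big(\xi(y)\cdot\Gamma_y^n+\av_{z\subset y}g_z\cdot\kappa'(z)P(y)\Big),
\end{equation}
where $\xi:=(\mp DP+\rho,\;P)$.

\medskip\noindent
\emph{Step 3: the expectation.} We have $\E|D^{1/2}P|^2=D_j+W_j$. By
(S2), applied at both ends of the block, $\max_y|\kappa'|\le Cn^{1/12}$
w.o.p.\ for each given cube $y$. Bound the first term of (\ref{expand})
by (\ref{av1}), and the second by (\ref{gap}) and (\ref{av2}). Then use
the Cauchy--Schwarz inequality in $y$, maximize over $u$, and take the
norm of $L^2(\Pi)$. By stationarity,
\begin{equation}
  \label{expect}
  \bM_N\big(\mp(D_j+W_j)e_j,\,e_j\big)^{1/2}\le
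  \big(\E\bM_n(\xi(0))\big)^{1/2}+Cn^{-1/4}(\Theta_nD_j)^{1/2}.
\end{equation}
No independence between $\xi(y)$ and the matrices $M_z^n$ is needed,
because (\ref{av1}) holds for all $\xi$ simultaneously.

We expand $\E\bM_n(\xi(0))$. By (\ref{diag}),
\[
  \E\bM_n(\mp DP,P)\le J^\pm_n(D)\,\E|D^{1/2}P|^2=J_n^\pm(D)\,(D_j+W_j).
\]
Next, $\hat\kappa e_j=D\nabla\Phi_j-D_j\nabla_j\Phi$, and the
divergence-free field $\nabla_j\Phi$ is orthogonal to $\nabla\psi$ in
$L^2(\Pi)$. Therefore
\[
  \E\,e_j\cdot\hat\kappa\nabla\psi=-\E\,\hat\kappa e_j\cdot\nabla\psi
  =\pm W_j,\qquad\text{that is,}\qquad\E\rho_j=0 .
\]
By (\ref{diag}), the cross term between $(\rho,0)$ and $(\mp De_j,e_j)$
is a deterministic multiple of $\rho_j$, so it has mean zero. The
remaining terms are at most
\[
  C\Theta_n\|D^{-1/2}\rho\|_2\big(\|D^{1/2}\nabla\psi\|_2
  +\|D^{-1/2}\rho\|_2\big).
\]
By (\ref{L4}), $\|D^{-1/2}\hat\kappa D^{-1/2}\|_4\le C\sqrt{m/n}$, and
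so $\|D^{-1/2}\rho\|_2\le CD_j^{1/2}m/n$. Altogether,
\[
  \E\bM_n(\xi(0))\le(D_j+W_j)\big(J^\pm_n(D)+C\Theta_n(m/n)^{3/2}\big).
\]
Insert this in (\ref{expect}) and square. Since $m/n\le3n^{-1/8}$, we
obtain (\ref{step}).
\qed

\begin{corollary}
  \label{cor-iter}
  Let $n$ be large, $D$ admissible at level $n$, and $N\ge2n$. There is
  a matrix $D'$, admissible at level $N$ with a constant depending only
  on $C_0$, such that
  \[
    J_N^\pm(D')\le J^\pm_n(D)+Cn^{-1/16}\,\Theta_n .
  \]
  Suppose that $n\to\infty$ and $N\ge n^2$. In the isotropic case
  $(D_1')^2\sim2V(4^N)$. In the two-axis case $D_3'=D_3$ and
  $(D_1')^{3/2}\sim N\log2/(12\pi\sqrt{D_3})$.
\end{corollary}

\proof Choose $n=n_0<\dots<n_r=N$ with $n_i^{7/8}\le n_{i+1}-n_i\le
3n_i^{7/8}$, and apply Proposition \ref{prop-step} at each step. As long
as $D$ is admissible, $W_1/D_1=O(n^{-1/8})$. In the isotropic case,
step $i$ therefore increases $D_1^2$ by
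$(2+o(1))(V(4^{n_{i+1}})-V(4^{n_i}))$. In the two-axis case it increases
$D_1^{3/2}$ by $(1+o(1))(n_{i+1}-n_i)\log2/(12\pi\sqrt{D_3})$. Both
increments are of order $n_{i+1}-n_i$. By induction, admissibility
persists with a fixed constant. Summing the increments gives the
asymptotics.

Finally, $\sum_in_i^{-3/16}\le Cn^{-1/16}$. Adding the two inequalities
(\ref{step}) shows that $1+J^++J^-$ grows by a factor of at most
$1+Cn_i^{-3/16}$ at step $i$. Hence $\Theta_{n_i}\le C\Theta_n$ for all
$i$, and we can sum (\ref{step}).
\qed

\begin{lemma}
  \label{lem-order}
  For large $n$ we have $\Theta_n\le C$, and the matrix $\bar D^n$ with
  entries $(\beta_i/\alpha_i)^{1/2}$ is admissible at level $n$, with a
  constant independent of $n$.
\end{lemma}

\proof Apply Corollary \ref{cor-iter} from one fixed large level, with
$D=\nu$. This gives $\Theta_n\le C$, so $\alpha_i\le C/\nu_i$ and
$\beta_i\le C\nu_i$. It remains to show that $\alpha_i\beta_i\ge c$.

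Let $Q$ have side $\ell_n$, and let $u$ be harmonic in $Q$ with boundary
values $x_i$. Then $e_i\cdot g_Q(u)=1$, and so $\cE_Q(u)\ge c$. By
(\ref{weak}) with $v=u-x_i$, we have $e_i\cdot q^n_Q(u)\ge\cE_Q(u)/2$
w.o.p. On this event (\ref{def-M}) gives
$M^n_Q(e_i,0)\,M^n_Q(0,e_i)\ge1/4$. The Cauchy--Schwarz inequality now
yields $\alpha_i\beta_i\ge c$.
\qed

We next find a scale at which $J^+$ is small. The reason is that
otherwise some harmonic function would have its mean flux opposite to
its mean gradient, whereas their scalar product is an energy.

\begin{lemma}
  \label{lem-scale}
  For every large $n$ there is $a\in[n,2n]$ with $J_a^+(\bar D^a)\le
  Cn^{-1/80}$.
\end{lemma}

\proof Consider the levels $a=n+6hi$, $0\le i\le n^{1/20}$. For such an
$a$ let $N:=a+6h$. Take a cube $Q$ of side $\ell_N$, tile it by cubes
$y$ of side $2^{a+h_a}$, and tile these by cubes $z$ of side $\ell_a$.

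A function harmonic in $Q$ is harmonic in each $z$, so
$M^a_Q\le\av_zM^a_z$. By (\ref{av1}), (\ref{av3}) and Lemma
\ref{lem-order}, $|\E M^a_Q(\xi)-\bM_N(\xi)|\le Cn^{-1/4}|\xi|_\nu^2$.
Here $\nu=\nu(n)$ is comparable to $\nu(a)$. Hence
\[
  0\le\bM_a(\xi)-\E M_Q^a(\xi)\le\bM_a(\xi)-\bM_{a+6h}(\xi)
  +Cn^{-1/4}|\xi|^2_\nu .
\]
Take the trace with respect to $|\cdot|_\nu$ and sum over the levels.
The sum telescopes and $\Theta$ is bounded. So one of the levels $a$
satisfies
\begin{equation}
  \label{defect}
  \bM_a(\xi)-\E M^a_Q(\xi)\le Cn^{-1/20}|\xi|_\nu^2
  \qquad\text{for all }\xi .
\end{equation}

Fix this $a$ and a direction $j$. Put $D:=\bar D^a$,
$\xi:=D_j^{-1/2}(-D_je_j,e_j)$ and $J:=\bM_a(\xi)\le C$. Since
$\alpha_jD_j=\beta_j/D_j$, we have $J=2(\alpha_jD_j-\mu_j)$ and
\[
  \bM_a\,\xi=\tfrac12J\,\big(-D_j^{-1/2}e_j,\;D_j^{1/2}e_j\big).
\]
Let $v$ and $v_z$ be maximizers for $M^a_Q(\xi)$ and $M^a_z(\xi)$. By
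(\ref{maxim}) and (\ref{defect}), $\E\av_z\cE_z(v-v_z)\le Cn^{-1/20}$.
Also $\cE_Q(v)=M_Q^a(\xi)$ is moderate, and its mean is at most $C$.
Write
\[
  \Gamma^a_y(v)=\av_{z\subset y}M_z^a\,\xi+\av_{z\subset y}\Gamma^a_z(v-v_z).
\]
By Lemma \ref{lem-av}, the first term is $\bM_a\xi$ up to a negligible
error. The scalar product of the second term with a vector $\xi'$ is at
most $(\av_zM_z^a(\xi'))^{1/2}(\av_z\cE_z(v-v_z))^{1/2}$. Using Lemma
\ref{lem-av} again, including (\ref{av3}), we obtain
\begin{equation}
  \label{opposite}
  \E\av_y\Big(\big|D^{1/2}g_y(v)+\tfrac12Je_j\big|^2
  +\big|D^{-1/2}q^N_y(v)-\tfrac12Je_j\big|^2\Big)\le Cn^{-1/20}.
\end{equation}

We apply Lemma \ref{lem-dc} to $v$, at level $N$, on the cube $Q'$
concentric with $Q$ and of half its side. Take $\varphi=1$ on the middle
half of $Q'$. Let $R:=2^{a+h_a+h}$. Let $w(x)$ be the mean of $v$ over
the sites of $x+[0,R]^d$, and let $G_y$ be the mean gradient of $v$ in
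the cube of side $R$ that has the same corner as $y$. By the Poincar\'e
and Cauchy--Schwarz inequalities,
\[
  \|v-w\|_{Q'}\le CR\|\nabla v\|_Q,\qquad
  \|\nabla w-G\|_{Q'}\le C2^{-h/2}\|\nabla v\|_Q .
\]
Since $R/\ell_N\le2^{-h}$, the error in Lemma \ref{lem-dc} is
negligible. Each $G_y$ is an average of vectors $g_{y'}(v)$, so
(\ref{opposite}) remains true on $Q'$ with $G_y$ in place of $g_y(v)$.
Therefore
\[
  0\le\E\av_{y\subset Q'}\varphi(y)\,\cE_y(v)\le
  \E\av_{y\subset Q'}\varphi(y)\,G_y\cdot q^N_y(v)+\eps
  \le-cJ^2+Cn^{-1/40}.
\]
This holds for every $j$, which proves the lemma.
\qed

\proofof{Proposition \ref{prop-hom}} Given a large $N$, apply Lemma
\ref{lem-scale} with $n=\lfloor\sqrt N/2\rfloor$. Then apply Corollary
\ref{cor-iter} from the level $a$ so obtained, with $D=\bar D^a$, and
call the result $D^N$. The bounds on $J_N^\pm$ follow, and so do the
isotropic asymptotics.

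In the two-axis case $u(x)=x_3$ is harmonic, with $g_Q(u)=e_3$ and
$e_3\cdot q_Q^N(u)=\cE_Q(u)=1/6$. By (\ref{def-M}),
$6(1/6-D_3^N)^2\le D_3^NJ^+_N(D^N)$, so $D_3^N\to1/6$. Hence
$(D_1^N)^{3/2}\sim\sqrt6\,\log(4^N)/(24\pi)$. This agrees with the
formula in Theorem \ref{thm-two}.
\qed

\section{The invariance principle}
\label{sec-ip}

Let $D:=D^n$. Let $K$ be the power of two in $[n^{20d},2n^{20d})$, and
put
\[
  \ell:=2^{n+h},\qquad T=T_n:=K^6\ell^2,\qquad
  \hat x:=(TD)^{-1/2}x .
\]
The ratios $T_{n+1}/T_n$ are bounded, and $\log T_n\sim\log4^n$. In
particular $D^n_i\sim D_i(T_n)$. We first show that the resolvent
converges at every starting point.

\begin{proposition}
  \label{prop-res}
  Let $f\in C_c^\infty(\R^d)$ and $f_n(x):=f(\hat x)$. Let $u$ be the
  bounded solution of
  \[
    u-TLu=f_n-T\Delta_Df_n .
  \]
  For all $R,\delta>0$, we have $\max_{|\hat x|\le R}|u(x)-f_n(x)|
  \le\delta$ w.o.p.
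\end{proposition}

\proof The maximum principle gives $|u|\le C$, and hence $|Lu|\le C/T$.
Put $N:=n+3h$ and $\eta:=n^{-1/320}$, and tile $\R^d$ by cubes $y$ of
side $\ell$.

\medskip\noindent
\emph{Step 1: the good event.} The ball $B:=\{|x|\le K\sqrt T\}$
contains polynomially many of the cubes $y$. We claim that, w.o.p.,
$|k^N|+2^N|b^{4^N}|\le n^4$ on $B$ and, for all $y\subset B$,
\begin{equation}
  \label{good}
  \eta^{-1}\big|D^{-1/2}(q_y^N(u)-Dg_y(u))\big|+\big|D^{-1/2}q_y^N(u)\big|
  \le C\big(\|\nabla u\|_y+T^{-1/2}\big).
\end{equation}
For functions harmonic in $y$, this follows from (S1), Proposition
\ref{prop-hom}, (\ref{av1}) and (\ref{av3}). Let $u'$ be harmonic in $y$
and equal to $u$ on $\partial y$. Then
$\cE_y(u-u')=-\ell^{-d}\sum_{x\in y}(u-u')Lu$. By Poincar\'e's
inequality,
\[
  \|\nabla(u-u')\|_y\le C\ell/T=CK^{-3}T^{-1/2}.
\]
The contribution of $u-u'$ to the left side of (\ref{good}) is at most
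$Cn^5$ times this, which proves the claim. We work on this event and on
the event of Lemma \ref{lem-dav}.

\medskip\noindent
\emph{Step 2: comparison with $\Delta_D$.} Let $Q_x$ be the cube of side
$K^2\ell$ centered at $x$. Define
\[
  \vartheta(x):=\exp(-|\hat x|^{1/2}),\qquad
  \|F\|_*:=\sup_x\vartheta(x)\|F\|_{Q_x},\qquad
  S:=\|\nabla u\|_*+T^{-1/2}<\infty .
\]
Translation by $x$ has norm at most $1/\vartheta(x)$ for $\|\cdot\|_*$.
So by (\ref{heat}), for $t\ge t_0:=K^2\ell^2$ and $r\le2$,
\begin{equation}
  \label{conv}
  \|(D^{1/2}\nabla)^re^{t\Delta_D}F\|_*\le Ct^{-r/2}e^{\sqrt{t/T}}\|F\|_* .
\end{equation}
The same bound holds for convolution with the right side of
(\ref{heat}).

For $|x|\ge K\sqrt T/2$ we have $\vartheta(x)\le e^{-n^2}$. All the
fields below are bounded by $C^n$ everywhere, since $|b|\le1$. The part
of space outside $\frac12B$ therefore contributes at most $\eta
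T^{-1/2}$ to each norm that we estimate, and we may disregard it.

Let $I$ be the vector field such that, for every finitely supported $F$,
$\sum F\cdot I$ is the right side of (\ref{form}) at level $N$ with $F$
in place of $\nabla v$. Then $Lu=\dv I$. Put
\[
  H:=D^{-1/2}e^{t_0\Delta_D}(I-D\nabla u),\qquad w:=e^{2t_0\Delta_D}u .
\]
In the convolution that defines $H$, freeze the kernel on each cube $y$.
By (\ref{heat}), this costs at most $Cn^5K^{-1}\|\nabla u\|_*$ in the
norm $\|\cdot\|_*$. The term containing $b^{4^N}$ is at most
$Cn^42^{-N}\le\eta T^{-1/2}$. What remains is the sum of the vectors
$D^{-1/2}(q^N_y(u)-Dg_y(u))$, weighted by $\ell^d$ times the frozen
kernel. So (\ref{good}) gives $\|H\|_*\le C\eta S$.

Applying $e^{2t_0\Delta_D}$ to the equation for $u$ and inverting
$1-T\Delta_D$, we find
\[
  w-e^{2t_0\Delta_D}f_n=\int_0^\infty e^{-t/T}
  \dv\big(D^{1/2}e^{(t+t_0)\Delta_D}H\big)\,dt .
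\]
Since $T/t_0=K^4$, (\ref{conv}) yields
\begin{equation}
  \label{w-est}
  \|w-f_n\|_*\le C\eta\sqrt T\,S+CK^{-4},\qquad
  \|D^{1/2}\nabla w\|_*\le CT^{-1/2}+C\eta\,S\log K .
\end{equation}

\medskip\noindent
\emph{Step 3: the energy.} Put $G_y:=\nabla w(y)$. By (\ref{heat}),
\begin{equation}
  \label{u-w}
  \|u-w\|_*\le CnK\ell S,\qquad \|\nabla w-G\|_*\le CS/K,\qquad
  \|\nabla w\|_*\le CS .
\end{equation}
Each $Q_x$ lies in the middle half of a cube of side $4K^2\ell\le\ell_N$
that is a union of cubes $y$. Apply Lemma \ref{lem-dc} there, at level
$N$, with $\varphi=1$ on the middle half. Multiply by $\vartheta(x)^2$
and take the supremum over $x$. By (\ref{good}) and (\ref{u-w}),
\[
  \|\nabla u\|_*^2\le CS\,\|D^{1/2}\nabla w\|_*+Cn^5(K^{-1}+2^{-h})S^2 .
\]
Combining this with (\ref{w-est}) and $\eta\log K\to0$ gives $S\le
CT^{-1/2}$. Then (\ref{w-est}) and (\ref{u-w}) give $\|u-f_n\|_*\le
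C\eta$.

\medskip\noindent
\emph{Step 4: from averages to points.} Let $|\hat x|\le R$, and let
$\bar u$ be the mean of $u$ on $Q_x$. Constants may now depend on $R$.
By Step 3 and Poincar\'e's inequality,
\[
  |\bar u-f_n(x)|\le C\eta,\qquad
  \|u-\bar u\|_{Q_x}\le CK^2\ell\,T^{-1/2}=C/K .
\]
Choose $t$ with $n^7\sqrt t=K^2\ell/2$. Then
$|u(x)-E^x_\omega u(Y_t)|\le Ct/T\le CK^{-2}$. By (\ref{nash}) and Lemma
\ref{lem-dav},
\[
  E_\omega^x|u(Y_t)-\bar u|\le Cn^{7d}\|u-\bar u\|_{Q_x}+Ce^{-n^2}
  \le Cn^{7d}/K .
\]
Hence $|u(x)-f_n(x)|\le C\eta$.
\qed

\proofof{Theorems \ref{thm-main} and \ref{thm-two}} Let
$\xi^n_r:=(T_nD^n)^{-1/2}X_{\lfloor rT_n\rfloor}$. Take a countable
family of functions $f\in C_c^\infty(\R^d)$ that is dense in the $C^2$
norm. By Proposition \ref{prop-res} and the Borel--Cantelli lemma, for
a.e.\ $\omega$ and every $f$ in the family,
\begin{equation}
  \label{gen}
  u(x)-f(\hat x)\to0,\qquad TLu(x)-\sum_i\partial_i^2f(\hat x)\to0,
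\end{equation}
uniformly for $\hat x$ in compact sets. Moreover
$u(X_t)-\sum_{t'<t}Lu(X_{t'})$ is a martingale.

Fix $R,r>0$. Apply optional stopping to the martingales associated with
finitely many bump functions at scale $r$. This shows that, uniformly in
$|\hat x|\le R$,
\begin{equation}
  \label{exit}
  P^x_\omega\Big(\sup_{r'\le\delta}|\xi^n_{r'}-\hat x|\ge r\Big)
  \le C_r\,\delta+o(1).
\end{equation}
By the strong Markov property and Aldous's criterion, the processes
$\xi^n$ stopped on leaving a fixed ball are tight. Their jumps tend to
zero. By (\ref{gen}), every limit point solves the martingale problem
for $\sum_i\partial_i^2$ until it leaves the ball; cf.\
\cite[Chap.~4]{ek}. Letting the radius grow, we see that $\xi^n/\sqrt2$
converges to standard Brownian motion. Since $T_{n+1}/T_n$ is bounded
and $D(t)$ is slowly varying, this proves part (a) of Definition
\ref{def-diff}.

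For part (b) it suffices to bound fourth moments. Fix $\delta$ so small
that the argument for (\ref{exit}), with $R=r=1$, bounds the left side
by $1/2$ w.o.p. By stationarity and a union bound, the same bound holds
w.o.p.\ for all $|\hat x|\le3n^2$. On this event the strong Markov
property gives
\[
  P_\omega\Big(\sup_{r\le\delta}|\xi^n_r|\ge2j\Big)\le2^{-j},
  \qquad 1\le j\le n^2 .
\]
Since $\sup_{r\le\delta}|\xi_r^n|\le C^n$ always, it follows that
$U_n:=E_\omega\sup_{r\le\delta}|\xi^n_r|^4\le C$ w.o.p. Hence
$\sup_nU_n<\infty$ almost surely.

The walk $Y$ is $X$ run with a Poisson clock, so Lemma \ref{lem-dav}
shows that $U_n$ is moderate. Hence also $\sup_n\E U_n<\infty$. Given a
large $t$, use the least $n$ with $\delta T_n\ge t$. We conclude that
$|(tD(t))^{-1/2}X_t|^2$ is uniformly integrable, both under $P_\omega$
for a.e.\ $\omega$ and under the averaged law. Thus (b) follows from (a).
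\qed

\section{Oriented lattices}
\label{sec-ex}

It remains to check the assumptions for the three examples.

\medskip

\proofof{Corollary \ref{cor-man}} Here $s_i\equiv1/6$, and $3b_i(x)$ is
the sign of the line through $x$ parallel to $e_i$. So (A1) and (A2)
hold.

Let $\pi^{(2)}_t$ be the heat kernel of $\Z^2$. Then $3b_1^t(0)$ is a
sum of independent signs with coefficients $\pi^{(2)}_t(x)$, $x\in\Z^2$.
The squares of the coefficients add up to
$\pi^{(2)}_{2t}(0)\sim1/(8\pi t)$. Hoeffding's inequality gives (A3).
Also $V'(t)=\pi^{(2)}_t(0)/9\sim1/(36\pi t)$, so that
$2V(t)\sim\log t/18\pi$.

In (A4), $F\circ\tau_{Rz}$ and $F\circ\tau_{Rz'}$ are independent unless
an axis-parallel line meets both boxes. This happens for a fraction
$O(K^{-2})$ of the pairs $z,z'$. So (A4) holds with $\gamma=2$, and
Theorem \ref{thm-main} applies.
\qed

The two-axis model has the same $s$, $b_1$ and $b_2$, and it has
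$b_3=0$. The same argument gives all the properties listed at the start
of Section \ref{sec-str}.

\medskip

We construct the six-vertex measure of Corollary \ref{cor-6v} by the
correspondence of Baxter, Kelland and Wu \cite{bkw}. Regard $\Z^2$ as
the medial lattice of a square lattice. On the latter, sample the
critical random-cluster model with cluster weight $4$. The interfaces
between primal and dual clusters partition the edges of $\Z^2$ into
loops. Orient each loop by an independent fair coin.

We use the following results of Duminil-Copin, Sidoravicius and Tassion
\cite{dst}.
\begin{itemize}
\item[(F1)] The critical infinite-volume measure is unique, hence
  self-dual, and it has no infinite cluster.
\item[(F2)] Under any boundary conditions, a large square annulus of
  radii $r$ and $2r$ contains an open circuit around its hole with
  probability at least $c$. The same holds for dual circuits.
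\item[(F3)] There is $\gamma>0$ such that an event depending on a box of
  radius $r$, and an event depending on the complement of the concentric
  box of radius $r'\ge2r$, have covariance at most $C(r/r')^\gamma$ in
  absolute value.
\end{itemize}

\proofof{Corollary \ref{cor-6v}} Every vertex has two incoming and two
outgoing arrows, and $s_i\equiv1/4$. This gives (A1). Property (A2)
follows from (F1).

For (A4), take two boxes of radius $R$ at distance $MR$, with $M$ large.
By (F2), with probability at least $1-CM^{-c}$, each box is surrounded
by an open circuit within distance $\sqrt M R$. In that case no loop
meets both boxes. Given the loops, functions of the arrows in the two
boxes are then independent. Their conditional means depend only on the
configuration within distance $\sqrt MR$ of the respective box. By (F3),
the covariance of two such functions bounded by $1$ is $O(M^{-c})$.
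Summing over pairs of boxes gives (A4).

For (A3), summation by parts gives $Z_t=\sum_\lambda\pm a_\lambda$. The
sum is over the loops, the signs are independent, and
\[
  a_\lambda:=\tfrac12\sqrt t\sum_{x:\;x+(0,1)^2\text{ is inside }\lambda}
  \nabla_2\pi_t(x).
\]
By (\ref{heat}) and $\sum_x\nabla_2\pi_t(x)=0$, for $t\ge1$,
\[
  |a_\lambda|\le C\min\Big(1,\frac{\mathrm{diam}\,\lambda}{\sqrt t}\Big)^2
  \exp\Big(-\frac{\mathrm{dist}(0,\lambda)}{2\sqrt t}\Big).
\]
Let $N(x,r)$ be the number of loops of diameter at least $100r$ that
meet $x+[-r,r]^2$. When $r=1$, count all loops that meet this square.
Then
\begin{equation}
  \label{loops}
  \sum_\lambda a_\lambda^2\le C\sum_{r=2^i\le\sqrt t}\ \sum_{x\in r\Z^2}
  \frac{r^4}{t^2}\,e^{-|x|/\sqrt t}\,N(x,r).
\end{equation}
The coefficients on the right have a sum bounded uniformly in $t$.

The variables $N(x,r)$ have uniformly exponential tails. This is trivial
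for bounded $r$. For large $r$, every loop counted crosses a fixed
annulus as in (F2), of radius comparable to $r$. It does so alongside a
crossing cluster of the configuration restricted to the annulus, and
each such cluster borders at most two crossing strands. Explore the
clusters of the inner boundary one at a time. Given those already
explored, the rest of the configuration is stochastically dominated by
the wired measure on the annulus. By (F2), it contains a further
crossing with probability at most $1-c$.

By (\ref{loops}) and convexity, $\sum_\lambda a_\lambda^2$ has a
uniformly bounded exponential moment. Since $\E e^{c|Z_t|}\le
2\,\E\exp(\frac12c^2\sum_\lambda a_\lambda^2)$, the exponential bound of
(A3) follows.

Finally, $\nabla_2\pi_t\le0$ in the upper half-plane. For large $t$, it
is at most $-ct^{-3/2}$ on the square of side $\sqrt t$ centered at
$(0,100\sqrt t)$. By (F2), with probability at least $c$, this square is
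surrounded by both an open and a dual circuit within the upper
half-plane. A loop $\lambda$ separating these circuits has
$|a_\lambda|\ge c$. Hence $\E Z_t^2=\E\sum_\lambda a_\lambda^2\ge c$, and
Theorem \ref{thm-main} applies.
\qed

\end{document}
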